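\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\obs}[1]{[\![#1]\!]}

\title[Charney's Conjecture for 3D Convection]{Charney's Conjecture, Data Assimilation and a Temperature-Based Regularity Criterion for Three-Dimensional Convection in a Box}
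\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove Charney's conjecture, that the history of the temperature determines the velocity, for three-dimensional Rayleigh--B\'enard convection in a rectangular box with no-slip walls and insulated sides. Two Leray--Hopf weak solutions whose temperatures lie between those of the plates, and agree in an arbitrarily small ball during a time interval, coincide on that interval. This holds for \emph{all Rayleigh and Prandtl numbers and all aspect ratios}, and neither regularity nor genericity is assumed. For solutions bounded by $R$ in $H^1$, we show that $C(1+R)^6$ thermometers in almost any position are determining. We also construct a Lipschitz determining map and an exponentially convergent data assimilation algorithm from finitely many temperature observations. Finally, we obtain a necessary and sufficient regularity criterion in terms of such observations, with no measurement of the velocity. The proof rests on the fact that a velocity perturbation invisible to the temperature carries almost no pressure near the heated plate, and therefore cannot exist at a corner of the box.
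\end{abstract}
\maketitle

\section{Introduction}

A forecast requires the present state of a system, while measurements provide only a part of it. They are sparse in space, and some state variables may not be measured at all. Data assimilation uses the equations of motion to recover the missing part. In 1969, Charney, Halem and Jastrow \cite{CHJ} proposed, on the basis of numerical experiments, that the history of the temperature alone suffices to recover the wind. This proposal is known as \emph{Charney's conjecture}. Its standard test case is Rayleigh--B\'enard convection.

Much of the rigorous theory of data assimilation for fluids is built on the nudging algorithm of Azouani, Olson and Titi \cite{AOT}. For convection, it is known that the \emph{velocity} determines the temperature. Farhat, Jolly and Titi \cite{FJT} proved this in two dimensions. Balakrishna and Biswas \cite{BB}, following Biswas and Price \cite{BP}, treated three-dimensional Leray--Hopf solutions under a condition on the observed velocity. They constructed a determining map, and showed for the Navier--Stokes equations that their condition is a regularity criterion on the weak attractor.

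The converse direction is harder. Once the velocity is known, the temperature error solves a stable advection--diffusion equation. Once the temperature is known, the velocity error solves the linearized Navier--Stokes equations, which may be unstable. Farhat, Lunasin and Titi proved the conjecture for convection in porous media \cite{FLT1} and for a planetary geostrophic model \cite{FLT2}. In both, the momentum equation is linear and dissipative. Farhat, Glatt-Holtz, Martinez, McQuarrie and Whitehead \cite{FGMMW} obtained synchronization at infinite Prandtl number, and synchronization up to an error at large finite Prandtl number. For the full Boussinesq system the numerical evidence is mixed. Temperature nudging can fail \cite{Altaf}, and doubt about the conjecture in this setting is expressed in \cite{FLT2}. On the other hand, Fossella et al.\ \cite{Fos} recently recovered two-dimensional turbulent convection from temperature data with an ensemble Kalman filter.

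In this paper, we prove the conjecture for the full three-dimensional Boussinesq system in a rectangular box $\Omega$, with no-slip walls, isothermal plates and insulated sides. Throughout, the temperature takes values between those of the two plates, and it is observed in an arbitrary nonempty open set $\omega\subset\Omega$. Our main result (Theorem \ref{main}) is that, for any two Leray--Hopf solutions on an open time interval $J$,
\begin{equation}\label{intro}
\theta^1=\theta^2\ \text{ in }\omega\times J\quad\Longrightarrow\quad (u^1,\theta^1)=(u^2,\theta^2)\ \text{ in }\Omega\times J .
\end{equation}
There is no restriction on the viscosity, the diffusivity or the dimensions of the box. We prove the linearized version of \eqref{intro} as well, and deduce the following.
\begin{itemize}
\item For all Leray--Hopf solutions, the temperature in $\omega$ is asymptotically determining. Finitely many temperature observations determine the flow to any prescribed accuracy (Corollary \ref{approx}).
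\item For solutions bounded in $H^1$, finitely many temperature observations give a Lipschitz determining map (Theorem \ref{detmap}). They also drive a variational algorithm that converges exponentially and is stable under noise (Theorem \ref{sync}).
\item If the $H^1$ bound is $R$, almost every set of $C(1+R)^6$ temperature nodes is determining (Theorem \ref{nodes}). This is the same power of $R$ as in the velocity-based theory \cite{BP,BB}, where the resolution is $h\sim R^{-2}$.
\end{itemize}

The proof does not use decay of the velocity error. If two flows have the same temperature $T$, their difference $w$ is tangent to the isotherms. This constraint gives a transport equation for the pressure difference along $\nabla T$. It also forces the pressure difference on the bottom plate to solve a homogeneous Neumann problem, so that it is constant there. Near a vertex of the box, $w$ is therefore an approximate solution of the \emph{heat} equation with Dirichlet conditions. We show that a nonzero $w$ has a nonzero polynomial blow-up at the vertex. This polynomial field is divergence free and odd in each variable, which is impossible.

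The principle that a corner obstructs invisibility comes from scattering theory \cite{BPS}. The blow-up uses Poon's parabolic frequency function \cite{Poon}, in the form of the Dirichlet quotient of \cite{BT,FS}. The new ingredient is the control of the pressure.

The geometry matters: \eqref{intro} is false in the horizontally periodic layer used in \cite{BB} (Remark \ref{geometry}), and we do not settle the asymptotic form of the conjecture there. The mesh thresholds below come from compactness and are not explicit. We make no claim about the convergence of temperature nudging.

\subsection{A Regularity Criterion Based On The Temperature}
Let $I_h\theta$ denote temperature observations at resolution $h$. Let $\cS_R$ be the set of regular solutions $(\tilde u,\tilde\theta)$ on $[0,1]$ that are bounded by $R$ in $H^1$. The quantity
\begin{equation}\label{M}
M_{h,R}(t)=\min_{(\tilde u,\tilde\theta)\in\cS_R}\Big(\int_0^1\|I_h\theta(t+s)-I_h\tilde\theta(s)\|_{L^2(\omega)}^2\,ds\Big)^{1/2}
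\end{equation}
depends on the unknown solution only through the data. We show in Section \ref{sec:reg} that if $M_{h,R}(t)$ is below a positive threshold for one sufficiently small $h$, then the Leray--Hopf solution that produced the data is regular on $[t+\frac12,t+1]$. Conversely, $M_{h,R}$ vanishes for regular solutions bounded by $R$. Thus the program of \cite{BB}, in which regularity and synchronization are deduced from the data, can be carried out without observing the velocity.

\section{3-D Boussinesq Equation In A Box}

\subsection{Model}
Let $\Sigma=(0,\ell_1)\times(0,\ell_2)$ and $\Omega=\Sigma\times(0,1)$, and let $\Gamma=\overline\Sigma\times\{0\}$ be the bottom plate. We write the temperature as $T=1-x_3+\theta$. For arbitrary $\nu,\kappa>0$, the equations are
\begin{equation}\label{bous}
\begin{aligned}
&\partial_tu-\nu\Delta u+(u\cdot\nabla)u+\nabla p=\theta e_3,\qquad\nabla\cdot u=0,\\
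&\partial_t\theta-\kappa\Delta\theta+u\cdot\nabla\theta=u_3,
\end{aligned}
\end{equation}
with boundary conditions
\begin{equation}\label{bc}
u=0\text{ on }\partial\Omega,\qquad\theta=0\text{ at }x_3=0,1,\qquad\partial_n\theta=0\text{ on }\partial\Sigma\times(0,1).
\end{equation}

\subsection{Notation}
Let $V_0$ be the space of divergence free fields in $H^1_0(\Omega)^3$, let $H_0$ be its closure in $L^2$, and let $P_\sigma$ be the orthogonal projection onto $H_0$. Let $V_1$ be the space of functions in $H^1(\Omega)$ that vanish on both plates. Put $H=H_0\times L^2(\Omega)$ and $V=V_0\times V_1$. For $U=(u,\theta)$ and $W=(w,\eta)$, define
\[
AU=(-\nu P_\sigma\Delta u,-\kappa\Delta\theta),\quad B(U,W)=(P_\sigma(u\cdot\nabla)w,\,u\cdot\nabla\eta),\quad LU=(P_\sigma(\theta e_3),u_3).
\]
Then \eqref{bous}--\eqref{bc} becomes
\begin{equation}\label{abs}
U'+AU+B(U,U)=LU.
\end{equation}
We write $|\cdot|$ for the norm of $H$, $\|U\|=|A^{1/2}U|$ for the norm of $V$, and $\|\cdot\|_p$ for Lebesgue norms. Constants may depend on $\nu,\kappa,\Omega$ without mention.

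The domain $D(A)$ consists of the $H^2$ elements of $V$ satisfying \eqref{bc}, and $|AU|$ is equivalent to the $H^2$ norm. For the velocity, this is Dauge's theorem on the Stokes system in convex polyhedra \cite{Dauge}. For the temperature, it follows by reflection. Hence the usual estimates hold:
\begin{equation}\label{B}
(B(U,W),W)=0,\qquad |B(U,W)|+|B(W,U)|\le C\|U\|\,\|W\|^{1/2}|AW|^{1/2}.
\end{equation}
Let $\E(a,b)=H^1(a,b;H)\cap L^2(a,b;D(A))$. This space embeds continuously in $C([a,b];V)$ and compactly in $L^2(a,b;V)$.

\subsection{Interpolant Operators}
Fix a nonempty open set $\omega\subset\Omega$ and a constant $c_0$. An \emph{interpolant of resolution $h\ge0$} is a linear map $I_h:V_1\to L^2(\omega)$ such that
\begin{equation}\label{interp}
\|I_h\varphi-\varphi\|_{L^2(\omega)}\le c_0h\|\varphi\|_{H^1(\Omega)}.
\end{equation}
Modal projections and volume element averages on a cube $\omega$ are examples of finite rank. The case $h=0$ is the restriction to $\omega$. In statements involving $I_h$, constants may also depend on $\omega$ and $c_0$. We set
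\[
\obs{\varphi}_t=\|\varphi\|_{L^2(\omega\times(t,t+1))},\qquad\obs{\varphi}=\obs{\varphi}_0 .
\]

\subsection{Well-Posedness}
\begin{definition}
A Leray--Hopf solution on an open interval $J$ is a weakly continuous function $U:J\to H$, belonging to $L^2_{loc}(J;V)$, which solves \eqref{abs} in $V'$ and satisfies, for a.e.\ $s$ and all $t\ge s$,
\begin{align*}
\|u(t)\|_2^2+2\nu\int_s^t\|\nabla u\|_2^2&\le\|u(s)\|_2^2+2\int_s^t(\theta,u_3),\\
\|\theta(t)\|_2^2+2\kappa\int_s^t\|\nabla\theta\|_2^2&\le\|\theta(s)\|_2^2+2\int_s^t(\theta,u_3).
\end{align*}
A solution is strong, or regular, on $[a,b]$ if it belongs to $\E(a,b)$. It is admissible if $0\le T\le1$.
\end{definition}

The maximum principle holds in Leray's approximation scheme. Hence all data with $u_0\in H_0$ and $0\le T_0\le1$ give rise to a global admissible Leray--Hopf solution, and this solution is bounded in $H$. We denote by $\cW_E$ the set of admissible Leray--Hopf solutions on $(0,1)$ with $\sup|U|\le E$. We denote by $\cS_R$ the set of admissible strong solutions on $[0,1]$ with $\sup\|U\|\le R$.

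The difference $W=U^1-U^2$ of two solutions satisfies
\begin{equation}\label{lin}
W'+AW+B(\bar U,W)+B(W,\bar U)=LW,\qquad\bar U=\tfrac12(U^1+U^2).
\end{equation}
We shall also consider other solutions of \eqref{lin}, in particular when $U^1=U^2$. If $\|\bar U\|\le R$, then \eqref{B} and Ladyzhenskaya's inequality give, for every solution $W\in\E$,
\begin{equation}\label{linest}
\frac{d}{dt}|W|^2+\|W\|^2\le C(1+R)^4|W|^2,\qquad
\frac{d}{dt}\|W\|^2+|AW|^2\le C(1+R)^4\|W\|^2 .
\end{equation}
The same estimates show that \eqref{lin}, with a source in $L^2(a,b;H)$ and initial data in $V$, is uniquely solvable in $\E(a,b)$.

We use the following classical facts. Their proofs for the Navier--Stokes equations \cite{CF,RRS} apply to \eqref{abs}, since $B$ obeys the same estimates and $L$ is bounded on $H$.
\begin{enumerate}[(F1)]
\item A Leray--Hopf solution is strong near every point of an open dense subset of $J$.
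\item $\cW_E$ is bounded in $L^2(0,1;V)$ and compact in $L^2(0,1;H)$. The set $\cS_R$ is bounded and weakly closed in $\E(0,1)$.
\item If $U\in\cW_E$ and $\tilde U\in\cS_R$, then $\int_s^1\|U-\tilde U\|^2\le C_R|U(s)-\tilde U(s)|^2$ for a.e.\ $s$.
\item There is $\eps_R>0$ such that, for $U,\tilde U$ as in (F3) and a.e.\ $s$, the bound $\|U(s)-\tilde U(s)\|\le\eps_R$ implies that $U$ is strong on $[s,1]$ with $\|U\|\le R+1$.
\end{enumerate}
Here (F3) is the weak--strong uniqueness estimate. Fact (F4) follows from local existence, weak--strong uniqueness and \eqref{linest}.

\subsection{Regularity Of The Temperature}
The next lemma is proved in the Appendix.

\begin{lemma}\label{analytic}
Let $U^1,U^2$ be strong solutions on $[a,b]$, and let $W\in\E(a,b)$ solve \eqref{lin}. Then $U^1,U^2,W$ belong to $C^\infty((a,b);D(A))$, and they are real analytic in $x\in\Omega$ for each $t\in(a,b)$.
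\end{lemma}

\begin{lemma}\label{temp}
Let $U$ be an admissible strong solution on $[a,b]$, and let $J=(a,b)$. Then
\begin{equation}\label{T}
\begin{gathered}
T\in C^1(J;W^{3,6}(\Omega)),\qquad\Delta T\in C(J;H^2(\Omega)),\qquad\partial_nT=0\text{ on }\partial\Sigma\times(0,1),\\
T=1,\quad\Delta T=0,\quad\partial_3T<0\quad\text{on }\Gamma\times J.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We have $\kappa\Delta\theta=\partial_t\theta+u\cdot\nabla T$. By Lemma \ref{analytic}, the right side belongs to $C^\infty(J;H^1)$ and vanishes on the plates. Reflect evenly across the sides and oddly across the plates. Elliptic regularity on the resulting torus gives $\theta\in C^\infty(J;H^3)$. Since $H^2(\Omega)$ is an algebra, the right side now belongs to $C^\infty(J;H^2(\Omega))\subset C^\infty(J;W^{1,6})$. The same argument gives $\theta\in C^\infty(J;W^{3,6})$.

After even reflection across the sides, $T$ is therefore a classical solution in $\R^2\times[0,1]$ of an advection--diffusion equation with bounded drift. It satisfies $T\le1$, with $T=1$ at $x_3=0$ and $T=0$ at $x_3=1$. The strong maximum principle and Hopf's lemma \cite{PW} give $\partial_3T<0$ on the whole plane $x_3=0$. This includes the edges and vertices of $\Gamma$.
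\end{proof}

\section{Determination Of The Velocity By The Temperature}

The main step is the following statement about the vertex $x=0$.

\begin{proposition}\label{corner}
Let $T$ satisfy \eqref{T} on an open interval $J$. Let $v\in C(J;H^2\cap V_0)$, $w\in C^1(J;H^2\cap V_0)$ and $q\in C(J;H^1)$. Assume that $T,v,w$ are smooth in $x\in\Omega$ for each $t$, and that
\begin{equation}\label{inv}
\partial_tw-\nu\Delta w+(v\cdot\nabla)w+(w\cdot\nabla)v+\nabla q=0,\qquad w\cdot\nabla T=0.
\end{equation}
Then, for each $t_0\in J$, the field $w(t_0)$ vanishes in a neighborhood of the origin in $\Omega$.
\end{proposition}

The proof occupies the next three subsections. After rescaling $t$, $v$ and $q$, we may take $\nu=1$. We work on a compact interval $[t_0-s_0,t_0]\subset J$. Constants are uniform on this interval, but may depend on $T,v,w$.

We write $x_h=(x_1,x_2)$, use the subscript $h$ for horizontal components, and put $\Omega_d=\Sigma\times(0,d)$. Since $W^{3,6}(\Omega)\subset C^2(\overline\Omega)$, we can fix $d>0$ with $\partial_3T\le-c<0$ in $\Omega_d$. Taking the divergence of \eqref{inv} shows that $q$ is smooth in $x\in\Omega$.

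\subsection{The Pressure On The Bottom Plate}
Apply $\Delta$ and $\partial_t$ to the identity $w\cdot\nabla T=0$. With summation over repeated indices, we obtain
\[
\nabla T\cdot\Delta w=-2\partial_iw_j\,\partial_{ij}T-w\cdot\nabla\Delta T,\qquad\nabla T\cdot\partial_tw=-w\cdot\nabla\partial_tT .
\]
The scalar product of the momentum equation in \eqref{inv} with $\nabla T$ therefore gives
\begin{equation}\label{g}
\nabla T\cdot\nabla q=g:=a_{ij}\partial_iw_j+b_jw_j,
\end{equation}
where
\[
a_{ij}=-2\partial_{ij}T-v_i\partial_jT\in W^{1,6},\qquad b_j=\partial_j(\partial_tT-\Delta T)-\partial_jv\cdot\nabla T\in H^1 .
\]
For any bounded weight $\rho\ge0$, H\"older's inequality yields
\begin{equation}\label{gest}
\begin{aligned}
\|\rho g\|_2&\le C\big(\|\rho\nabla w\|_2+\|\rho w\|_3\big),\\
\|\rho\nabla g\|_2&\le C\big(\|\rho\nabla^2w\|_2+\|\rho\nabla w\|_3+\|\rho w\|_\infty\big),
\end{aligned}
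\end{equation}
with $C$ independent of $\rho$. In particular, $g\in H^1(\Omega)$.

At a fixed time, put $X=\nabla T/\partial_3T$. This is a $C^1$ vector field on $\overline{\Omega_d}$ with third component $1$. It is tangent to the sides, because they are insulated. Its integral curves issuing from $\Gamma$ thus define a $C^1$ diffeomorphism
\[
\Phi(y,z)=(\Phi_z(y),z),\qquad y\in\overline\Sigma,\quad0\le z\le d,
\]
of $\overline{\Omega_d}$, with $\Phi_0=\mathrm{id}$ and with Jacobian bounded above and below. Let $P=\nabla q$. Differentiating \eqref{g}, we find
\begin{equation}\label{transport}
\partial_z(P\circ\Phi)=\Big(\frac{\nabla g-(\nabla^2T)P}{\partial_3T}\Big)\circ\Phi\in L^2(\Omega_d).
\end{equation}
Hence $P\circ\Phi\in C([0,d];L^2(\Sigma))$. Moreover, $\nabla_y(q\circ\Phi)=(D\Phi_z)^\top(P_h\circ\Phi)$. Letting $z\to0$, we see that the trace $q^0=q|_\Gamma$ belongs to $H^1(\Sigma)$, and that
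\begin{equation}\label{trace}
(P_h\circ\Phi)|_{z=0}=\nabla q^0 .
\end{equation}

\begin{lemma}\label{wall}
At each time, $\nabla q^0=0$ on $\Sigma$.
\end{lemma}

\begin{proof}
Put $\sigma=1-T$, which is comparable to $x_3$ in $\Omega_d$, and $m=\partial_3\sigma|_\Gamma>0$. Choose $0\le\beta\in C_c^\infty(0,1)$ with integral $1$, and let $\beta_\eps=\eps^{-1}\beta(\cdot/\eps)$. Given $\chi=\chi(x_h)\in C^\infty(\overline\Sigma)$, define in $\Omega_d$
\[
Y=\frac{\nabla\chi}{|\nabla\sigma|^2}\in W^{2,6}(\Omega_d),\qquad\Psi_\eps=\beta_\eps(\sigma)Y.
\]
For small $\eps$, the field $\Psi_\eps$ vanishes near $\Gamma$ and for $x_3\ge C\eps$. We extend it by zero and use it to test the momentum equation in \eqref{inv}.

\emph{The pressure term.} In the coordinates $(y,z)$, we have $\int\beta_\eps(\sigma\circ\Phi)\,dz\to1/m(y)$ uniformly in $y$. Also, $Y$ is horizontal and equals $m^{-2}\nabla\chi$ on $\Gamma$. The continuity of $P\circ\Phi$ in $z$ and \eqref{trace} give
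\begin{equation}\label{plimit}
\int_\Omega\nabla q\cdot\Psi_\eps\longrightarrow\int_\Sigma m^{-3}\nabla q^0\cdot\nabla\chi .
\end{equation}

\emph{The inertial terms.} The field $\partial_tw+(v\cdot\nabla)w+(w\cdot\nabla)v$ belongs to $H^1_0$, so its norm in $L^2(\Omega_{C\eps})$ is $O(\eps)$. Since $\|\Psi_\eps\|_2=O(\eps^{-1/2})$, its contribution tends to zero.

\emph{The viscous term.} Green's formula gives
\begin{equation}\label{green}
\int_\Omega\Delta w\cdot\Psi_\eps=\int_{\Omega_d}w\cdot\big(\beta_\eps''(\sigma)\nabla\chi+\beta_\eps'(\sigma)Y_1+\beta_\eps(\sigma)\Delta Y\big)+\int_{\partial\Sigma\times(0,d)}\partial_nw\cdot\Psi_\eps,
\end{equation}
where $Y_1=(\Delta\sigma)Y+2(\nabla\sigma\cdot\nabla)Y$. We treat the four terms in turn.

The first term is exactly zero. Indeed, since $w\cdot\nabla\sigma=0$, it equals $\int w\cdot\nabla(\beta_\eps''(\sigma)\chi)$, and $w\in V_0$.

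On $\Gamma$ we have $\nabla_h\sigma=0$ and $\partial_3^2\sigma=\Delta\sigma=0$. Hence $\partial_3Y=0$ there, and the continuous field $Y_1$ vanishes on $\Gamma$. Since $\partial_3w\in H^1(\Omega)\subset C([0,1];L^2(\Sigma))$, we have $\|w(\cdot,x_3)\|_{L^2(\Sigma)}\le Cx_3$. The second term is therefore at most $C\sup_{\Omega_{C\eps}}|Y_1|$, and the third is at most $C\eps^{1/2}\|\Delta Y\|_2$. Both tend to zero.

For the last term, consider the side $x_1=0$; the other three are the same. The field $\partial_1w\in H^1$ has zero trace on $\Gamma$. With $k_\eps=\|\nabla^2w\|_{L^2(\Omega_{C\eps})}$, Poincar\'e's inequality in $x_3$ gives $\|\partial_1w\|_{L^2(\Omega_{C\eps})}\le C\eps k_\eps$. The one-dimensional trace inequality in $x_1$ then gives
\[
\int_{\{x_1=0,\ x_3<C\eps\}}|\partial_1w|^2\le C\eps k_\eps(\eps k_\eps+k_\eps)\le C\eps k_\eps^2 .
\]
On this side, $\Psi_\eps$ has $L^2$ norm $O(\eps^{-1/2})$. So the last term in \eqref{green} is at most $Ck_\eps$, which tends to zero.

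It follows that the right side of \eqref{plimit} vanishes for every $\chi\in C^\infty(\overline\Sigma)$. By density we may take $\chi=q^0$, and the lemma follows.
\end{proof}

\subsection{A Weighted Estimate Near The Vertex}
Since $X_h=0$ on $\Gamma$, we have $|X_h|\le Cx_3$, and so $|\Phi_z(y)-y|\le Cz^2$. For a small fixed $r>0$, define the time-dependent tube
\[
\cT=\{\Phi(y,z):y\in\Sigma,\ |y|<r,\ 0<z<r\}.
\]
We choose $r$ so small that $3r<\min(\ell_1,\ell_2,d)$, that $\Omega\cap B_{r/2}\subset\cT\subset B_{2r}$, and that in the tube
\begin{equation}\label{mono}
\partial_z|\Phi(y,z)|^2=2z+2(x_h\cdot X_h)\circ\Phi\ge z .
\end{equation}
Here $B_r$ is the ball of radius $r$ about the origin. Take $\zeta\in C_c^\infty(B_{3r})$ equal to $1$ on $B_{2r}$. We regard $w^*=\zeta w$ as a field on the octant $\mathcal O=(0,\infty)^3$, where it belongs to $H^2\cap H^1_0$.

\begin{lemma}\label{weighted}
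Let $\rho=e^{-|x|^2/(8s)}$ and $f=(\partial_t-\Delta)w^*$. For all small $s>0$, uniformly in time,
\[
\|\rho f\|_2\le C\big(\|\rho\nabla w^*\|_2+\|\rho w^*\|_3\big)+C\sqrt s\,\big(\|\rho\nabla^2w^*\|_2+\|\rho\nabla w^*\|_3+\|\rho w^*\|_\infty\big)+Ce^{-r^2/(32s)} .
\]
\end{lemma}

\begin{proof}
Outside $\cT$ we have $\rho\le e^{-r^2/(32s)}$, and $f$ is bounded in $L^2$. This gives the last term. Inside $\cT$ we have $w^*=w$ and $f=-P-(v\cdot\nabla)w-(w\cdot\nabla)v$. Since $v\in L^\infty$ and $\nabla v\in L^6$, only $P$ needs attention.

By \eqref{mono}, for $0\le z'\le z<r$,
\[
\rho(\Phi(y,z))\le e^{-(z-z')^2/(16s)}\rho(\Phi(y,z')).
\]
By \eqref{trace} and Lemma \ref{wall}, $P_h\circ\Phi$ vanishes at $z=0$. Hence, for a.e.\ $y$,
\[
|(\rho P_h)(\Phi(y,z))|\le\int_0^ze^{-(z-z')^2/(16s)}\,\rho(\Phi(y,z'))\,|\partial_z(P_h\circ\Phi)(y,z')|\,dz' .
\]
Young's convolution inequality in $z$ and \eqref{transport} give
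\[
\|\rho P_h\|_{L^2(\cT)}\le C\sqrt s\,\big(\|\rho\nabla g\|_{L^2(\cT)}+\|\rho P\|_{L^2(\cT)}\big).
\]
By \eqref{g}, $|P_3|\le C(|g|+|P_h|)$. For small $s$ we can thus absorb the term containing $P$, and obtain
\[
\|\rho P\|_{L^2(\cT)}\le C\|\rho g\|_{L^2(\cT)}+C\sqrt s\,\|\rho\nabla g\|_{L^2(\cT)} .
\]
It remains to apply \eqref{gest} with the weight $\rho\mathbf 1_{\cT}$.
\end{proof}

\subsection{Blow-Up At The Vertex}
The right side of Lemma \ref{weighted} contains second derivatives of $w^*$, so the pressure is not a lower order term in the usual sense. The next lemma shows that the factor $\sqrt s$, which becomes $e^{-\tau/2}$ below, is enough.

\begin{lemma}\label{freq}
Let $\cH\ge1$ be a self-adjoint operator with compact inverse in a real Hilbert space $\mathcal X$, with norm $|\cdot|$. Let $Z\in C^1([\tau_0,\infty);\mathcal X)\cap C([\tau_0,\infty);D(\cH))$ satisfy, for some $C,c>0$,
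\begin{equation}\label{ineq}
|Z'+\cH Z|\le Ce^{-\tau/2}|\cH Z|+C\exp(-ce^\tau).
\end{equation}
Assume that, for every $\eps>0$,
\begin{equation}\label{lower}
|Z(\tau)|\ge\exp(-\eps e^\tau)\quad\text{for all large }\tau.
\end{equation}
Then, along a sequence $\tau_n\to\infty$, $Z/|Z|$ converges in $\mathcal X$ to an eigenvector of $\cH$.
\end{lemma}

\begin{proof}
All inequalities below are for large $\tau$. Put $F=Z'+\cH Z$. By \eqref{lower}, the last term of \eqref{ineq} can be absorbed, so $|F|\le Ce^{-\tau/2}|\cH Z|$. Define
\[
\hat Z=Z/|Z|,\qquad\Lambda=(\cH\hat Z,\hat Z)\ge1,\qquad\mathcal D=|(\cH-\Lambda)\hat Z| .
\]
Then $|F|/|Z|\le Ce^{-\tau/2}(\mathcal D+\Lambda)$ and
\[
\tfrac12\Lambda'=-\mathcal D^2+\big((\cH-\Lambda)\hat Z,F\big)/|Z|,\qquad(\log|Z|)'=-\Lambda+(\hat Z,F)/|Z| .
\]
By Young's inequality, there is $C_1>0$ such that
\begin{equation}\label{ric}
\Lambda'+\mathcal D^2\le C_1e^{-\tau}\Lambda^2 .
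\end{equation}
Using $Ce^{-\tau/2}\mathcal D\le\mathcal D^2/\Lambda+C^2e^{-\tau}\Lambda$, we also obtain
\begin{equation}\label{decay}
\big(\log(\Lambda|Z|)\big)'\le-\frac{\mathcal D^2}{\Lambda}+C_1e^{-\tau}\Lambda-\Lambda+Ce^{-\tau/2}(\mathcal D+\Lambda)\le-\frac\Lambda2 .
\end{equation}

Suppose that $\Lambda\ge e^\tau/(2C_1)$ for all large $\tau$. Then \eqref{decay} gives $|Z|\le\Lambda|Z|\le C\exp(-e^\tau/(4C_1))$, contrary to \eqref{lower}. Hence $\Lambda(\tau_1)<e^{\tau_1}/(2C_1)$ for some large $\tau_1$. By \eqref{ric}, $(1/\Lambda)'\ge-C_1e^{-\tau}$, and so
\[
\frac1{\Lambda(\tau)}\ge\frac1{\Lambda(\tau_1)}-C_1e^{-\tau_1}\ge C_1e^{-\tau_1}\qquad(\tau\ge\tau_1).
\]
Thus $\Lambda$ is bounded, and \eqref{ric} gives $\int_{\tau_1}^\infty\mathcal D^2<\infty$. Choose $\tau_n\to\infty$ with $\mathcal D(\tau_n)\to0$. Then $\hat Z(\tau_n)$ is bounded in $D(\cH)$. Along a subsequence, $\Lambda(\tau_n)$ converges and $\hat Z(\tau_n)$ converges in $\mathcal X$ to a unit vector. Since $\cH$ is closed, this is an eigenvector.
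\end{proof}

\begin{proof}[Proof of Proposition \ref{corner}]
Suppose that $w(t_0)$ does not vanish identically in any neighborhood of the origin. For $s=e^{-\tau}$ and $\xi\in\mathcal O$, define
\[
Z(\xi,\tau)=e^{-|\xi|^2/8}\,w^*(\sqrt s\,\xi,t_0-s).
\]
A direct computation gives
\[
Z'+\cH Z=F:=s\,e^{-|\xi|^2/8}f(\sqrt s\,\xi,t_0-s),\qquad\cH=-\Delta+\frac{|\xi|^2}{16}-\frac34 .
\]
We consider $\cH$ on $L^2(\mathcal O)^3$ with Dirichlet conditions. By odd reflection, it is the harmonic oscillator on $\R^3$, restricted to fields whose components are all odd in each variable. Hence $\cH\ge\frac32$, its inverse is compact, and its eigenvectors have the form $e^{-|\xi|^2/8}Q(\xi)$, where each component of $Q$ is a polynomial that is odd in each variable. We also have the standard estimate
\begin{equation}\label{osc}
\|\nabla^2Z\|_2+\|(1+|\xi|)\nabla Z\|_2+\|(1+|\xi|^2)Z\|_2\le C\|\cH Z\|_2 .
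\end{equation}
Since $w^*$ has bounded support, $Z$ has the regularity required in Lemma \ref{freq}.

We check \eqref{ineq}. At time $t_0-s$, a change of variables gives
\[
\|F\|_2=s^{1/4}\|\rho f\|_2,\qquad\|\rho\nabla^kw^*\|_p=s^{\frac3{2p}-\frac k2}\|(\nabla+\xi/4)^kZ\|_p .
\]
The pairs $(k,p)$ occurring in Lemma \ref{weighted} are $(1,2)$, $(0,3)$, $(2,2)$, $(1,3)$ and $(0,\infty)$. For each of them, \eqref{osc} and the Sobolev inequalities bound the last norm by $C\|\cH Z\|_2$. Therefore
\[
\|F\|_2\le Cs^{1/4}\big(s^{1/4}+s^{1/2}+s^{1/2}(s^{-1/4}+2)\big)\|\cH Z\|_2+Ce^{-c/s}\le C\sqrt s\,\|\cH Z\|_2+Ce^{-c/s},
\]
which is \eqref{ineq}.

We check \eqref{lower}. For each $r'\in(0,r)$, continuity in time gives $\|w(t_0-s)\|_{L^2(\Omega\cap B_{r'})}\ge c(r')>0$ for small $s$. Hence $\|Z\|_2\ge c(r')e^{-r'^2/(8s)}$. Since $r'$ is arbitrary, \eqref{lower} holds.

By Lemma \ref{freq}, $Z/\|Z\|_2$ converges in $L^2$ along a sequence to $e^{-|\xi|^2/8}Q$, with $Q\neq0$ as above. On any bounded subset of $\mathcal O$, the field $e^{|\xi|^2/8}Z$ is divergence free for large $\tau$. Thus
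\[
\partial_1Q_1+\partial_2Q_2+\partial_3Q_3=0
\]
in $\mathcal O$, and hence in $\R^3$. The first term is even in $\xi_1$ and the other two are odd in $\xi_1$. So $\partial_1Q_1=0$, and since $Q_1$ is odd in $\xi_1$, we get $Q_1=0$. In the same way $Q_2=Q_3=0$. This is a contradiction.
\end{proof}

\subsection{Uniqueness From Temperature Observations}

\begin{theorem}\label{linear}
Let $U^1,U^2$ be admissible strong solutions on $[a,b]$, possibly equal. Let $W=(w,\eta)\in\E(a,b)$ be any solution of \eqref{lin}. If $\eta=0$ in $\omega\times(a,b)$, then $W=0$.
\end{theorem}

\begin{proof}
By analyticity (Lemma \ref{analytic}), $\eta=0$ in $\Omega\times(a,b)$. Put $v=\frac12(u^1+u^2)$ and $T=\frac12(T^1+T^2)$. The temperature component of \eqref{lin} is
\[
\partial_t\eta-\kappa\Delta\eta+v\cdot\nabla\eta+w\cdot\nabla T=0 .
\]
Hence \eqref{lin} reduces to \eqref{inv}. The properties \eqref{T} are preserved under averaging, so Lemmas \ref{analytic} and \ref{temp} give the hypotheses of Proposition \ref{corner}. For each $t\in(a,b)$, the field $w(t)$ therefore vanishes in a nonempty open subset of $\Omega$. By analyticity, $w(t)=0$.
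\end{proof}

\begin{theorem}[Charney's conjecture]\label{main}
Let $\nu,\kappa,\ell_1,\ell_2>0$ be arbitrary, and let $\omega\subset\Omega$ be a nonempty open set. Let $U^1,U^2$ be admissible Leray--Hopf solutions of \eqref{bous}--\eqref{bc} on an open interval $J$. If $\theta^1=\theta^2$ a.e.\ in $\omega\times J$, then $U^1(t)=U^2(t)$ for all $t\in J$.
\end{theorem}

\begin{proof}
By (F1), both solutions are strong near each point of an open dense subset of $J$. There they coincide, by Theorem \ref{linear} with $W=U^1-U^2$. Weak continuity gives equality on all of $J$.
\end{proof}

\begin{corollary}\label{approx}
For all $E,\eps>0$ there exist $h_0,\delta>0$ such that, for $h\le h_0$ and $U^1,U^2\in\cW_E$,
\[
\obs{I_h(\theta^1-\theta^2)}\le\delta\quad\Longrightarrow\quad\int_0^1|U^1-U^2|^2\,dt\le\eps^2 .
\]
In particular, if two admissible Leray--Hopf solutions on $(0,\infty)$ satisfy $\obs{\theta^1-\theta^2}_t\to0$ as $t\to\infty$, then $\int_t^{t+1}|U^1-U^2|^2\to0$.
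\end{corollary}

\begin{proof}
If the first statement fails, there are pairs $U^1_n,U^2_n\in\cW_E$ and interpolants with $h_n\to0$ for which the conclusion fails, while $\obs{I_{h_n}(\theta^1_n-\theta^2_n)}\to0$. By \eqref{interp} and (F2), $\obs{\theta^1_n-\theta^2_n}\to0$. By (F2) again, a subsequence converges in $L^2(0,1;H)$ to two distinct elements of $\cW_E$ with the same temperature in $\omega$. This contradicts Theorem \ref{main}. The second statement follows by taking $h=0$, since the energy inequality and $|\theta|\le1$ bound both solutions in $H$ for $t\ge1$.
\end{proof}

\begin{remark}\label{geometry}
Theorem \ref{main} fails in a horizontally periodic layer, where $u=e^{-\nu\pi^2t}\sin(\pi x_3)e_1$, $\theta=0$ has the same temperature as the state of rest. It also fails in a circular cylinder, where the swirl of an axisymmetric solution can be reversed without changing the temperature.
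\end{remark}

\section{Determining Map And Data Assimilation}

In this section we consider solutions with a uniform bound in $V$. In Section \ref{sec:reg}, this bound is replaced by a condition on the data.

\subsection{An Observability Inequality}
Because Theorem \ref{linear} covers the case $U^1=U^2$, we can pass from uniqueness to an estimate that is linear in the observations.

\begin{proposition}\label{observ}
For all $R>0$ and $\gamma\in(0,1)$ there exist $h_1,C_*>0$ with the following property. If $h\le h_1$, $U^1,U^2\in\cS_R$ and $W=(w,\eta)=U^1-U^2$, then
\begin{equation}\label{obsineq}
\|W(1)\|\le\frac\gamma4\|W(0)\|+C_*\obs{I_h\eta}.
\end{equation}
\end{proposition}

\begin{proof}
Otherwise there are $h_n\to0$ and pairs $U^1_n,U^2_n\in\cS_R$ that violate \eqref{obsineq} with $C_*=n$. By uniqueness of strong solutions, their initial data differ. Let $W_n=(w_n,\eta_n)$ be their difference, normalized so that $\|W_n(0)\|=1$. Then
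\begin{equation}\label{viol}
\|W_n(1)\|>\frac\gamma4+n\obs{I_{h_n}\eta_n}.
\end{equation}
By \eqref{linest} and \eqref{lin}, $W_n$ is bounded in $\E(0,1)$. So \eqref{viol} and \eqref{interp} give $\obs{\eta_n}\to0$.

Along a subsequence, $U^1_n,U^2_n,W_n$ converge weakly in $\E(0,1)$ and strongly in $L^2(0,1;V)$. The limits $U^1,U^2$ belong to $\cS_R$. The limit of $W_n$ solves \eqref{lin}, and its temperature component vanishes in $\omega\times(0,1)$. By Theorem \ref{linear}, this limit is zero. Now \eqref{linest} gives $\|W_n(1)\|^2\le C_R\int_0^1\|W_n\|^2\to0$, contradicting \eqref{viol}.
\end{proof}

\subsection{Determining Map}
Let $\cK_R$ be the set of admissible strong solutions on $\R$ with $\sup\|U\|\le R$. These are the trajectories on the weak attractor that are bounded by $R$ in $V$.

\begin{theorem}\label{detmap}
Let $R,\gamma,h_1,C_*$ be as in Proposition \ref{observ}, and let $h\le h_1$.
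\begin{enumerate}[(a)]
\item If $U^1,U^2$ are admissible strong solutions on $[t-n,t]$ with $\|U^i\|\le R$, then
\begin{equation}\label{iter}
\|U^1(t)-U^2(t)\|\le2R\gamma^n+C_*\sum_{j=1}^n\gamma^{j-1}\obs{I_h(\theta^1-\theta^2)}_{t-j}.
\end{equation}
\item The determining map $I_h\theta\mapsto U$ is well defined on the observations of $\cK_R$. It commutes with time translations and satisfies
\[
\|U^1(t)-U^2(t)\|\le\frac{C_*}{1-\gamma}\,\sup_{s\le t-1}\obs{I_h(\theta^1-\theta^2)}_s .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Iterating \eqref{obsineq} gives (a). Letting $n\to\infty$ gives the estimate in (b), so the map is well defined. It commutes with translations because \eqref{abs} is autonomous.
\end{proof}

\subsection{Synchronization}
We use sequential four-dimensional variational assimilation \cite{LDT}. The error recursion below is of the kind used in moving horizon estimation \cite{ABB}.

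Suppose that the data are $\mathsf d=I_h\theta+\mathsf e$, where the measurement error satisfies $\obs{\mathsf e}_n\le\varrho$ for all integers $n\ge0$. Fix $\mu>0$ and an arbitrary first guess $G_0\in V$. Given $G_n$, let $\tilde U_n$ be any minimizer over $\tilde U=(\tilde u,\tilde\theta)\in\cS_R$ of
\begin{equation}\label{cost}
\mathcal J_n(\tilde U)=\|\tilde U(0)-G_n\|^2+\mu^2\obs{I_h\tilde\theta-\mathsf d(n+\cdot)}^2,\qquad\text{and set}\quad G_{n+1}=\tilde U_n(1).
\end{equation}
A minimizer exists by (F2) and weak lower semicontinuity.

\begin{theorem}\label{sync}
Let $R,\gamma,h_1,C_*$ be as in Proposition \ref{observ}. Let $h\le h_1$ and $\mu\ge2C_*/\gamma$. If $U$ is an admissible strong solution on $[0,\infty)$ with $\|U\|\le R$, then
\[
\sup_{0\le s\le1}\|\tilde U_n(s)-U(n+s)\|\le C_R\Big(\gamma^n\|G_0-U(0)\|+\frac{\mu\varrho}{1-\gamma}\Big),\qquad n\ge0 .
\]
\end{theorem}

\begin{proof}
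Let $E_n=\|G_n-U(n)\|$. Since $U(n+\cdot)\in\cS_R$ is a competitor in \eqref{cost}, we have $\mathcal J_n(\tilde U_n)^{1/2}\le E_n+\mu\varrho$. Hence $W=(w,\eta)=\tilde U_n-U(n+\cdot)$ satisfies
\[
\|W(0)\|\le2E_n+\mu\varrho,\qquad\obs{I_h\eta}\le E_n/\mu+2\varrho .
\]
Proposition \ref{observ} gives $E_{n+1}\le\gamma E_n+2\mu\varrho$. Therefore $E_n\le\gamma^nE_0+2\mu\varrho/(1-\gamma)$. The result follows from the bound on $\|W(0)\|$ and \eqref{linest}.
\end{proof}

\subsection{Determining Nodes}
For point measurements we can give an explicit number of sensors. We follow the approach of Friz and Robinson \cite{FR}, which combines analyticity with a dimension bound.

\begin{theorem}\label{nodes}
There is $C=C(\nu,\kappa,\Omega)$ with the following property. Let $R>0$ and $N\ge C(1+R)^6$. Then, for almost every $(x^1,\dots,x^N)\in\Omega^N$, any two admissible strong solutions on $[0,\infty)$ with $\|U^i\|\le R$ and
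\[
\lim_{t\to\infty}\big(\theta^1(x^j,t)-\theta^2(x^j,t)\big)=0,\qquad j=1,\dots,N,
\]
satisfy $\|U^1(t)-U^2(t)\|\to0$. In particular, all the nodes may be placed in an arbitrarily small ball.
\end{theorem}

\begin{proof}
\emph{Step 1.} We bound the dimension of $\mathcal A_R=\{U(0):U\in\cK_R\}$ by Ladyzhenskaya's argument. With $t_*=(1+R)^{-4}$, \eqref{linest} shows that differences of elements of $\cK_R$ satisfy
\[
\|W(t_*)\|^2\le\frac C{t_*}\int_0^{t_*}\|W\|^2\le C(1+R)^4|W(0)|^2 .
\]
The unit ball of $H^1(\Omega)$ can be covered by $\exp(C\eps^{-3})$ balls of radius $\eps\le1$ in $L^2$ \cite{BS}. So a subset of $\mathcal A_R$ of diameter at most $\delta$ in $H$ is mapped, in time $t_*$, into a union of $\exp(C(1+R)^6)$ sets of diameter at most $\delta/2$. Since $\mathcal A_R$ is bounded and invariant, its upper box dimension in $H$ is at most $C(1+R)^6$. Consequently the set
\[
\mathcal Y=\{\theta^1(0)-\theta^2(0):U^1,U^2\in\cK_R\}\subset L^2(\Omega)
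\]
has upper box dimension less than $N$, if the constant in the theorem is large enough. Its elements are analytic in $\Omega$.

\emph{Step 2.} We claim that, for almost every choice of nodes, no nonzero $\eta\in\mathcal Y$ vanishes at all of them. If such an $\eta$ exists, it has finite order of vanishing at each node. So there are multi-indices $\alpha_j$ with
\[
\partial^{\alpha_j}\eta(x^j)=0,\qquad\nabla\partial^{\alpha_j}\eta(x^j)\ne0 .
\]
Fix the $\alpha_j$, a closed box $K\subset\Omega$ with rational vertices, and an integer $n$. Put $k=2+\max|\alpha_j|$, and let $l$ be a large integer depending on $k$. As there are countably many such choices, it suffices to consider nodes in $K$ and functions $\eta$ with
\[
\|\eta\|_{H^l(K)}\le n,\qquad|\nabla\partial^{\alpha_j}\eta(x^j)|\ge1/n .
\]
For two such functions, interpolation gives $\|\eta-\eta'\|_{C^k(K)}\le C\|\eta-\eta'\|_2^{1-(k+2)/l}$. If $l$ is large, they can therefore be covered by $C\eps^{-N'}$ balls of radius $\eps$ in $C^k(K)$, with $N'<N$ and with centers among these functions.

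Suppose that $\eta$ lies in the ball with center $\eta_0$, and that $\eps$ is small. Then $x^j$ lies in
\[
\{x\in K:|\partial^{\alpha_j}\eta_0|\le\eps,\ |\nabla\partial^{\alpha_j}\eta_0|\ge1/(2n)\}.
\]
This set has measure at most $C\eps$. Indeed, by the $C^k$ bound, it is covered by a fixed number of small boxes, on each of which one partial derivative of $\partial^{\alpha_j}\eta_0$ is bounded away from zero. The configurations under consideration thus have outer measure at most $C\eps^{N-N'}$. Letting $\eps\to0$ proves the claim.

\emph{Step 3.} Fix nodes as in Step 2, and let $t_n\to\infty$. Along a subsequence, $U^i(t_n+\cdot)$ converges to some $\hat U^i\in\cK_R$, weakly in $\E$ and strongly in $L^2(V)$ on bounded intervals. Point evaluation is continuous on $H^2$, so $\hat\theta^1-\hat\theta^2$ vanishes at the nodes at all times. By Step 2, $\hat\theta^1=\hat\theta^2$, and by Theorem \ref{main}, $\hat U^1=\hat U^2$. Finally, \eqref{linest} gives
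\[
\|U^1(t_n)-U^2(t_n)\|^2\le C_R\int_{t_n-1}^{t_n}\|U^1-U^2\|^2\to0
\]
along the subsequence. Since $(t_n)$ was arbitrary, the theorem follows.
\end{proof}

\section{An Observable Regularity Criterion}\label{sec:reg}

Recall the quantity $M_{h,R}$ defined in \eqref{M}. The minimum there is attained, by (F2).

\begin{theorem}\label{criterion}
For all $E,R>0$ there exist $h_0(E,R),\delta(E,R)>0$ with the following property. Let $U$ be an admissible Leray--Hopf solution on $(t,t+1)$ with $|U|\le E$. If
\[
M_{h,R}(t)\le\delta(E,R)\qquad\text{for some }h\le h_0(E,R),
\]
then $U$ is regular on $[t+\frac12,t+1]$, and $\|U\|\le R+1$ there. Conversely, if $U$ is regular on $[t,t+1]$ with $\|U\|\le R$, then $M_{h,R}(t)=0$ for every $h$.
\end{theorem}

\begin{proof}
The converse is immediate from \eqref{M}. For the direct statement, take $t=0$ and enlarge $E$ so that $\cS_R\subset\cW_E$. With $C_R$ and $\eps_R$ as in (F3) and (F4), choose $\eps>0$ such that $16C_R\eps^2<\eps_R^2$. Let $h_0,\delta$ be given by Corollary \ref{approx}.

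If $\tilde U\in\cS_R$ attains the minimum in \eqref{M}, then $\int_0^1|U-\tilde U|^2\le\eps^2$. Averaging (F3) over $s\in(0,\frac14)$, we obtain
\[
\int_{1/4}^1\|U-\tilde U\|^2\le4C_R\eps^2 .
\]
Hence $\|U(s)-\tilde U(s)\|\le\eps_R$ for a set of $s\in(\frac14,\frac12)$ of positive measure. Now apply (F4).
\end{proof}

\begin{corollary}
Let $U$ be an admissible Leray--Hopf solution with $|U|\le E$.
\begin{enumerate}[(a)]
\item Suppose that $U$ is defined on $\R$, so that it lies on the weak attractor. Then $U$ is regular and bounded in $V$ if and only if $\sup_tM_{h,R}(t)\le\delta(E,R)$ for some $R$ and some $h\le h_0(E,R)$.
\item Suppose that $U$ is defined on $(0,\infty)$. Let $h\le\min\{h_0(E,R),h_1(R+1,\gamma)\}$, and assume that $\sup_{t\ge0}M_{h,R}(t)\le\delta(E,R)$. Then $U$ is regular for $t\ge\frac12$. The algorithm \eqref{cost}, run in $\cS_{R+1}$ from time $1$ with exact data and with $\mu$ as in Theorem \ref{sync}, converges to $U$ exponentially in $V$.
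\item Under the hypotheses of (b), let $\hat U$ be any other admissible Leray--Hopf solution on $(0,\infty)$ with $|\hat U|\le E$ and $I_h\hat\theta=I_h\theta$. Then $\|\hat U(t)-U(t)\|\to0$ exponentially.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{criterion} on every unit interval. This gives (a), and in case (b) it gives $\|U(t)\|\le R+1$ for $t\ge\frac12$. Theorem \ref{sync} then proves (b). In (c), both solutions have the same $M_{h,R}$, so both obey this bound, and \eqref{iter} applies.
\end{proof}

\section{Appendix}

We prove Lemma \ref{analytic} by the parameter trick of Angenent \cite{Ang}, using the localized translations of Escher, Pr\"uss and Simonett \cite{EPS}.

\begin{proof}[Proof of Lemma \ref{analytic}]
Take $a=0$, and fix $b'<b$ and $x^0\in\Omega$. Let $\phi\in C_c^\infty(\Omega)$ equal $1$ near $x^0$. For $(\lambda,\xi)$ near $(1,0)\in\R\times\R^3$ and $0\le t\le b'$, the map $\Theta_t(x)=x+t\phi(x)\xi$ is a diffeomorphism of $\Omega$ that equals the identity near $\partial\Omega$. Given a strong solution $U$, define $U^{\lambda,\xi}$ by
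\[
u^{\lambda,\xi}(x,t)=\det(D\Theta_t)(D\Theta_t)^{-1}u(\Theta_t(x),\lambda t),\qquad\theta^{\lambda,\xi}(x,t)=\theta(\Theta_t(x),\lambda t).
\]
By the Piola identity, $u^{\lambda,\xi}$ is divergence free. So $U^{\lambda,\xi}$ belongs to $\E=\E(0,b')$, depends continuously on $(\lambda,\xi)$, and has initial value $U(0)$.

Evaluate \eqref{bous} at $(\Theta_t(x),\lambda t)$, and multiply the momentum equation by $(D\Theta_t)^\top$. The pressure term is then a gradient, and $P_\sigma$ removes it. Together with the initial condition, this gives an equation
\[
\mathcal G(U^{\lambda,\xi},\lambda,\xi)=0\quad\text{in }L^2(0,b';H)\times V .
\]
The map $\mathcal G$ is a polynomial of degree two in its first argument. Its coefficients are smooth in $(x,t)$ and analytic in $(\lambda,\xi)$, so $\mathcal G$ is analytic near $(U,1,0)$ in $\E\times\R^4$. At this point, its derivative in the first argument is
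\[
W\mapsto\big(W'+AW+B(U,W)+B(W,U)-LW,\ W(0)\big),
\]
which is an isomorphism, as noted after \eqref{linest}. By the analytic implicit function theorem, $(\lambda,\xi)\mapsto U^{\lambda,\xi}\in\E$ is analytic.

Differentiating in $\lambda$ gives $t^k\partial_t^kU\in\E$ for all $k$. Hence $U\in C^\infty((0,b');D(A))$. For fixed $t>0$ and small $\xi$, we have $U^{1,\xi}(x,t)=U(x+t\xi,t)$ in a ball $\mathcal B$ about $x^0$. Analyticity in $\xi$ gives $\|\partial^\alpha U(t)\|_{L^2(\mathcal B)}\le C^{|\alpha|+1}\alpha!$ for all $\alpha$, so $U(t)$ is analytic near $x^0$.

Finally, the triple $(U^1,U^2,W)$ solves a quadratic system, consisting of two copies of \eqref{abs} and of \eqref{lin}. Its linearization is triangular, with diagonal blocks of the form above. The same argument therefore applies to $W$.
\end{proof}

\end{document}
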